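\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\def\Q{\mathbb Q}\def\C{\mathbb C}\def\A{\mathbb A}
\def\Qb{\overline{\mathbb Q}}
\def\bU{\mathbb U}\def\bV{\mathbb V}\def\cL{\mathscr L}
\def\U{\mathrm U}\def\one{\mathbf 1}
\def\Hom{\operatorname{Hom}}\def\Ext{\operatorname{Ext}}
\def\holim{\operatorname*{holim}}
\def\ot{\otimes}\def\la{\langle}\def\ra{\rangle}

\begin{document}
\title{CM Regulators, Theta Series and Hecke $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi$ be a conjugate self-dual Hecke character of a CM field of degree $2d$ whose infinity type is $k$ times a CM type. We construct $d$ extensions of Nori motives whose regulator determinant is an algebraic multiple of the leading coefficient of $L(\psi,s)$ at $s=0$, as Beilinson's conjecture predicts. We assume that $k\ge3$, or that $k=1$ and $L(\psi,1)\ne0$. The case $k=1$ corresponds to $K_2$ of CM curves, such as Fermat curves.
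\end{abstract}
\maketitle

\section{Introduction}

Asakura and Otsubo \cite{AO} expressed periods and regulators of certain CM motives by values of the gamma function and of ${}_3F_2$. Behind such computations lies Beilinson's conjecture \cite{Be} that a determinant of regulators is a value of the $L$-function, which for a CM motive is a Hecke $L$-function. For imaginary quadratic fields this formula is due to Bloch \cite{Bl} and Deninger \cite{De}. For Fermat curves one knows individual elements with non-zero regulator (Ross \cite{Ro}, Otsubo \cite{Ot}; see also \cite{BLN}). The conjecture, however, asks for a determinant whose size grows with the degree of the CM field, and for its comparison with the $L$-value. For a recent study of a determinant of size two, see \cite{ABH}.

In this paper we prove such a comparison over arbitrary CM fields.

\begin{thm*}
Let $K$ be a CM field of degree $2d\ge4$ with a CM type $\Phi$. Let $\psi$ be a Hecke character of $K$ of infinity type $k\Phi$ with $\psi(\bar{\mathfrak a})=\overline{\psi(\mathfrak a)}$. Assume that
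\begin{equation}\tag{H}\label{H}
k\ge3,\qquad\text{or}\qquad k=1\ \text{ and }\ L(\psi,1)\ne0 .
\end{equation}
Then there are extensions $u_1,\dots,u_d\in\Ext^1(\one,M(\psi)^\vee(1))$ of Nori motives over $K$ such that
\[
\lim_{s\to0}s^{-d}L(\psi,s)\in\Qb^\times\cdot\det\bigl(r_v(u_i)\bigr)_{v\in\Phi,\ 1\le i\le d},
\]
where $r_v$ is the regulator at $v$.
\end{thm*}

For $k=1$ this concerns the value at $s=2$ of $L$-functions of CM abelian varieties. It applies to every Jacobi sum factor of a Fermat curve with non-zero central value (Corollary \ref{fermat}).

The theorem is Beilinson's formula in its formulation by mixed motives \cite{Sc}, up to $\Qb^\times$. We do not prove that the $u_i$ come from $K$-theory, or that they span the extension group. The near-central point, where the $K_1$-regulators of \cite{AO} lie, is not treated.

The proof compares both sides with the period matrix of $d$ theta series in the coherent cohomology of a unitary Shimura variety. Our first result, the period formula, says that the determinant of this matrix is the $L$-value. Our second result, the regulator formula, says that its entries are regulators. Both are stated in \S\ref{s-main} (Theorems \ref{period}, \ref{reg}). The first rests on an identity between cup products of theta series, the second on a descent from large ball quotients to a point.

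That periods of coherent cohomology in singular weight should be regulators was conjectured by Horawa \cite{Ho} and Oh \cite{Oh}, following Prasanna, Harris and Venkatesh. In weight one, related logarithms appear in the work of Duke--Li \cite{DL}, Ehlen and Viazovska. Comparing two orthogonal decompositions of a hermitian space is an idea of Shimura \cite{Sh1}. Adding a definite space and then dividing by its theta series goes back to Borcherds \cite{Bo}; compare \cite{YZZ,LiY}. Our cocycle extends the form of Kudla--Millson \cite{KM}. A different construction of extensions for imaginary quadratic fields, by Eisenstein cohomology, is due to Harder (see \cite{BC}). We use theorems of Bergeron--Millson--Moeglin \cite{BMM} and Liu \cite{Liu} on ball quotients, which rest on the endoscopic classification for unitary groups.

\medskip
\noindent{\bf Notations.}
We fix $\Qb\subset\C$ and write $a\sim b$ if $a\in\Qb^\times b$. We denote by $F$ the maximal real subfield of $K$, by $\A$ its ad\`eles, and by $\varepsilon$ the character of $K/F$. The set $\Phi$ is ordered and identified with the set of real places of $F$. The hermitian line $ax\bar y$ is written $\la a\ra$. The quotient $[G]=G(F)\backslash G(\A)$ has measure one. Throughout, $d\ge2$, $k\ge1$ and
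\[
q=k+1,\qquad n=k+2 .
\]

\section{CM Motives, Regulators and Periods}

\subsection{Motives of Hecke characters}
Let $\psi$ be as in the introduction; we assume \eqref{H} only where we say so. The unitary character $\mu=\psi N^{-k/2}$ restricts to $\varepsilon^k$ on $\A^\times$. The gamma factor of $L(\psi,s)$ is $((2\pi)^{-s}\Gamma(s))^d$. So $L(\psi,s)$ vanishes to order $d$ at $s=0$, and its leading coefficient satisfies
\begin{equation}\label{fe}
L^*(\psi,0)\sim\pi^{-dq}L(\psi,k+1)=\pi^{-dq}L(\mu,n/2).
\end{equation}
We work with Nori motives over $K$ with coefficients in $\Qb$ \cite{HM}. Let $M(\psi)$ be the rank one motive of $\psi$, and put $M=M(\psi)(-1)$. Its Hodge type is $(q,1)$ at each $v\in\Phi$.

\subsection{Regulators}
Choose a $\Qb$-basis $\gamma_v$ of the Betti realization of $M$ at $v$. Let
\[
u\in\Ext^1(\one,M(\psi)^\vee(1))=\Ext^1(M,\one)
\]
be the class of $0\to\one\to E\to M\to0$. In the complex Hodge realization of $E$ at $v$, the vector $\gamma_v$ has unique lifts $\gamma_v'\in F^q$ and $\gamma_v''\in\bar F^1$. We put
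\[
r_v(u)=2\pi i\,(\gamma_v'-\gamma_v'')\in\C .
\]
This is the regulator to real Deligne cohomology, written in a basis of Beilinson's rational structure.

The integrality condition of \cite{Sc} is automatic here. Indeed $M$ has weight $n\ge3$ and potentially good reduction, so $H^1(K_w,M_\ell^\vee)=0$ for every finite $w\nmid\ell$.

\subsection{Periods}
Let $p(\cdot,\cdot)$ be Shimura's period symbol \cite[\S32]{Sh2}. It is bilinear on $\mathbb Z[\Hom(K,\C)]$, takes real values modulo $\Qb^\times$, and satisfies $p(\bar\tau,\tau')=p(\tau,\bar\tau')=p(\tau,\tau')^{-1}$. Put $\Omega=p(\Phi,\Phi)^{1/2}$. We use three results of Shimura \cite{Sh1,Sh2,Sh3}.
\begin{enumerate}
\item[(P1)] Consider the theta functional of a skew-hermitian line over $K$ of CM type $\Phi'$. Its value on the product of an algebraic Schwartz function and a monomial $\prod_{\tau\in\Phi'}z_\tau^{j_\tau}$ in orthonormal Fock variables lies in
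\[
\Qb\cdot p(\Phi',\Phi')^{1/2}\prod_\tau\bigl(\sqrt\pi\,p(\tau,\Phi')\bigr)^{j_\tau}.
\]
(It is a CM value of a nearly holomorphic Hilbert modular form.)
\item[(P2)] At a point of a unitary Shimura variety corresponding to a product of abelian varieties of CM types $\Phi_i$, the cotangent space is a sum of lines indexed by $i<j$ and $\tau\in\Phi_i\setminus\Phi_j$. An algebraic vector of such a line is $\pi\,p(\tau,\Phi_i-\Phi_j)$ times a $\Qb$-rational cotangent vector of the compact dual.
\item[(P3)] For the motive of a Hecke character of infinity type $\Phi$, the period of an algebraic differential at $v\in\Phi$ is $\pi\,p(\Phi,v)$.
\end{enumerate}

\section{Theta Series on Unitary Shimura Varieties}

\subsection{Setting and notation}
Let $W=W_1\oplus\dots\oplus W_n$, where $W_i=\la1\ra$ for $i\le q$ and $W_n=\la-1\ra$. Fix $\delta_0=-\bar\delta_0\in K^\times$ such that $\mathrm{Im}\,v(\delta_0)$ has constant sign on $\Phi$. For a hermitian space $V$, multiplying the form by $\delta_0$ and taking the trace makes $V\ot W$ symplectic over $F$.

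Write $\mu=\mu_1\cdots\mu_n$, where $\mu_i|_{\A^\times}=\varepsilon$ and $\mu_iN^{1/2}$ has infinity type $\Phi$ for $i\le q$ and $\bar\Phi$ for $i=n$. Following \cite{Ku}, we split the Weil representation of $V\ot W_i$ over $\U(V)$ by $\mu_i$, and that of $V\ot W$ over $\U(V)\times\U(W)$ by $(\mu,\mu_1^{\dim V})$. These splittings are compatible with orthogonal sums. We choose the sign of $\delta_0$ so that $\U(V_v)$ fixes the vacuum vector when $V_v$ is positive definite. It then acts on the vacuum of $V\ot W$ by $\det^{-k}$ when $V_v$ is negative definite.

Let $\omega(V)$ be the finite part of the Weil representation of $V\ot W$, realized on $\Qb$-valued Schwartz functions. It depends only on $V\ot\A_f$. Let $\vartheta_V$ be the theta functional, normalized up to $\Qb^\times$ by a rational Schr\"odinger model. For $\varphi\in\omega(V)$ and a vector $P$ of the Fock space, put
\[
\theta_V(\varphi\ot P)(h,g)=\vartheta_V\bigl(\omega(h,g)(\varphi\ot P)\bigr),\qquad h\in[\U(V)],\ g\in[\U(W)].
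\]

Suppose that $V_v$ has signature $(N,1)$. The Fock space at $v$ is the polynomial ring in variables $x_{ja},y_j,u_a,t$ ($1\le j\le N$, $1\le a\le q$). They belong to $V^+\ot W^+$, $V^+\ot W^-$, $V^-\ot W^+$ and $V^-\ot W^-$ respectively. Up to algebraic factors, the spaces $\mathfrak p^\pm$ of $\U(V_v)$ and $\U(W_v)$ act by
\begin{align*}
X_j^+&=\textstyle\sum_ax_{ja}u_a+\partial_{y_j}\partial_t,&
X_j^-&=\textstyle y_jt+\sum_a\partial_{x_{ja}}\partial_{u_a},\\
Y_a^+&=\textstyle\sum_jx_{ja}y_j+\partial_{u_a}\partial_t,&
Y_a^-&=\textstyle u_at+\sum_j\partial_{x_{ja}}\partial_{y_j}.
\end{align*}
If $V_v$ is positive definite, one omits $u_a$ and $t$. Let $\xi_j,\bar\xi_j,\eta_a$ be the cotangent vectors dual to $X_j^+,X_j^-,Y_a^-$. Then
\[
\partial=\sum\xi_jX_j^+,\qquad\bar\partial=\sum\bar\xi_jX_j^-,\qquad\delta=\sum\eta_aY_a^-
\]
induce $\partial$ and $\bar\partial$ on the ball of $V_v$, and the Dolbeault operator on the ball of $W_v$.

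\subsection{The variety $Y$}\label{s-Y}
Let $Y$ be the Shimura variety of $\U(W)$ over $\Qb$, of a small level which we shrink as needed. It has dimension $dq$ and isolated cusps. The decomposition of $W$ gives a base point $y_0$. The points $[y_0,g]$, $g\in\U(W)(\A_f)$, are algebraic and Zariski dense.

The series $\theta_{\la1\ra}(\varphi\ot1)$ are restrictions of Siegel theta constants. They are algebraic sections of a line bundle $\cL$ on $Y$. By (P1), a holomorphic section of $\cL^m$, viewed as a function on $\U(W)(\A)$, is algebraic if and only if
\begin{equation}\label{alg}
\text{its values on $\U(W)(\A_f)$ lie in $\Qb\,\Omega^{mn}$.}
\end{equation}

Write $H^i(\cL^m)$ for the cohomology of the canonical extension to a toroidal compactification, in the limit over all levels. It is a $\Qb$-vector space, and we call its elements \emph{algebraic} classes. By Harris \cite{Ha}, $H^i(\cL^m)_\C$ is computed by slowly increasing Dolbeault forms, and harmonic cusp forms inject into it. They land in the image $H^i_!(\cL^m)_\C$ of the cohomology of the subcanonical extension. Every class in this image is represented by a square-integrable harmonic form.

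\subsection{The classes $\theta^J$}
Let $\bU=\la a\ra$ with $a\in\A_f^\times$, and let $J\subset\Phi$ satisfy $(-1)^{|J|}=\varepsilon(a)$. There is a hermitian line $U^J$ over $K$ with finite part $\bU$ which is negative exactly at $J$. We fix such an identification and a theta functional. Put
\[
\Psi^J=\bigwedge_{v\in J}(t^k\eta_1\cdots\eta_q)_v,\qquad
\theta^J_\bU(\varphi)=\int_{[\U(U^J)]}\theta_{U^J}(\varphi\ot\Psi^J)(h,\cdot)\,dh .
\]
This is a $(0,q|J|)$-form on $Y$ with values in $\cL$. It depends only on the image of $\varphi$ in the coinvariants $\sigma(\bU)$ of $\omega(\bU)$ under $\U(\bU)$. This is a non-zero irreducible representation of $\U(W)(\A_f)$ \cite[App.~D]{Liu}.

\begin{lem}\label{norm}
Let $J\ne\emptyset$, and let $\varphi$ have non-zero image in $\sigma(\bU)$. Then $\theta_\bU^J(\varphi)$ is a harmonic cusp form, and its square norm on $[\U(W)]$ is $\sim\pi^{-dn}L(\mu,n/2)$.
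\end{lem}
\begin{proof}
It is harmonic because $Y_a^+t^k=0$ at $v\in J$ and $Y_a^-1=0$ at $v\notin J$. The anisotropic kernel $W_0$ of $W$ is positive definite. At $v\in J$, the weights of $\U(1)$ on the Fock space of $U^J\ot W_0$ are at most $-k$. So the trivial character does not lift to $\U(W_0)$, and the form is cuspidal.

By the Rallis inner product formula \cite{Li}, the square norm is a rational multiple of the integral over $\U(1)(\A)$ of the matrix coefficient of $\varphi\ot\Psi^J$, for the Tamagawa measure. The real places contribute $\pi^d$, and the bad finite places contribute non-zero algebraic numbers. The result is
\[
\sim\pi^dL(\mu,n/2)\,L(\varepsilon,1)^{-1}L(\varepsilon^n,n)^{-1}.
\]
By Siegel--Klingen, $L(\varepsilon,1)\sim\pi^d$ and $L(\varepsilon^n,n)\sim\pi^{dn}$.
\end{proof}

Let $E_j$ be the complex vector space with basis $e_J$, $|J|=j$. For $(-1)^j=\varepsilon(a)$, put
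\[
\Lambda_j(\bU)=\Bigl\{\sum x_Je_J\in E_j\Bigm|\sum x_J\theta_\bU^J(\varphi)\text{ is algebraic for all }\varphi\in\omega(\bU)\Bigr\}.
\]
By \eqref{alg}, $e_\emptyset\in\Lambda_0(\bU)$ when $\varepsilon(a)=1$.

\begin{lem}\label{structure}
For $j\ge1$ we have $\Lambda_j(\bU)\ot_{\Qb}\C=E_j$.
\end{lem}
\begin{proof}
By Lemma \ref{norm}, $E_j$ injects into $\Hom_{\U(W)(\A_f)}(\sigma(\bU),H_!^{qj}(\cL))\ot\C$. We must show that this is an isomorphism. It suffices to find the discrete automorphic representations $\Pi$ with finite part $\sigma(\bU)$ that contribute harmonic $\cL$-valued forms of positive degree.

Let $\Pi^+$ and $\Pi^-$ be the lifts to $\U(q,1)$ of the trivial character of a positive and of a negative line. They have bases $x^Iy^{|I|}$ and $u^It^{k+|I|}$, where $I$ is a multi-index. So they are respectively cofree and free of rank one over $\C[Y_1^-,\dots,Y_q^-]$. Their Dolbeault cohomology is therefore one-dimensional, in degree $0$ and in degree $q$.

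Suppose that $\Pi$ is cuspidal. Its partial standard $L$-function, twisted by the splitting character, is $L(\mu,s)\prod_{i=0}^k\zeta_K(s+k/2-i)$. This has a pole at $s=n/2$, so $\Pi$ has a non-zero theta lift to the unitary group of a line (\cite{Wu}, \cite[App.~B]{Liu}). By local Howe duality and the conservation relation \cite{SZ}, the line is some $U^J$ and the lift is the trivial character. Thus $\Pi$ is not orthogonal to the lift from $U^J$. Hence the cuspidal contribution in degree $qj$ is exactly $E_j$.

Suppose that $\Pi$ is not cuspidal. Its constant term embeds it in a representation induced from $\chi|\cdot|_K^s\boxtimes\Pi_0$ on $\A_K^\times\times\U(W_0)(\A)$, with $\chi$ unitary and $s$ real. At a non-split finite place, the mixed model shows that the only exponent of the Weil representation is $\frac12-\frac{n-1}2$. So $s=-k/2$. Up to a shift, the infinitesimal character of $\Pi_v$ is that of $\Pi^+$, namely $(\frac k2,\frac k2,\frac k2-1,\dots,-\frac k2)$. Only its extreme entries differ by $k$, so it determines the inducing data at $v$. The induced representation has a unique irreducible submodule, and the mixed model embeds $\Pi^+$ in it. Hence $\Pi_v=\Pi^+$ for all $v$, and $\Pi$ contributes only in degree $0$.
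\end{proof}

\section{Main Theorems}\label{s-main}

From now on we fix $\bU=\la a\ra$ with $\varepsilon(a)=-1$, and write $\theta^v=\theta_\bU^{\{v\}}$. Choose a basis $\lambda_i=\sum_v\lambda_{iv}e_v$ ($1\le i\le d$) of $\Lambda_1(\bU)$. We call $\mathrm{Per}=(\lambda_{iv})^{-1}$ the \emph{period matrix}. It expresses the classes $\theta^v$ in an algebraic basis.

\subsection{Period formula}
\begin{thm}[Period formula]\label{period}
Assume \eqref{H}. Then
\[
\det\mathrm{Per}\sim\pi^{-dn/2}L(\mu,n/2).
\]
\end{thm}

\subsection{Regulator formula}
\begin{thm}[Regulator formula]\label{reg}
For every $k\ge1$ there are $u_1,\dots,u_d\in\Ext^1(M,\one)$ such that, for suitable $\Qb$-bases $\gamma_v$,
\[
\bigl(r_v(u_i)\bigr)=\pi^{-k/2}\,\mathrm{Per}.
\]
\end{thm}

\subsection{Beilinson's formula}
Under \eqref{H}, the two theorems and \eqref{fe} give
\[
\det\bigl(r_v(u_i)\bigr)\sim\pi^{-d(k+n)/2}L(\mu,n/2)\sim L^*(\psi,0).
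\]
This is the theorem of the introduction.

Let $C$ be the Fermat curve of degree $N$ over $K=\Q(\zeta_N)$. By Weil, $H^1(C)$ is the sum of the motives $M(j_{a,b})$ of the Jacobi sum characters, where $a,b,a+b\not\equiv0\bmod N$. These characters are conjugate self-dual, and their infinity types are CM types. Since $H^1(C)^\vee(1)=H^1(C)(2)$, we obtain the following.

\begin{cor}\label{fermat}
Suppose that $[\Q(\zeta_N):\Q]=2d\ge4$ and $L(j_{a,b},1)\ne0$. Then there are $d$ extensions $u_i$ of $\one$ by the summand $M(j_{-a,-b})(2)$ of $H^1(C)(2)$ such that $L(j_{a,b},2)\sim\pi^{2d}\det(r_v(u_i))$.
\end{cor}

\section{Key Lemmas}

\subsection{Key Lemma 1}
Let $V_v$ have signature $(N,1)$. Put $A_a=\sum_jx_{ja}\xi_j$ and $B=\sum_jy_j\bar\xi_j$. Define
\[
P_0=A_1\cdots A_q,\qquad P=(A_1+t\eta_1)\cdots(A_q+t\eta_q),
\]
\[
\Xi_0=\Bigl(B+\sum u_a\eta_a\Bigr)P_0,\qquad\Xi_1=BP,\qquad\Psi=(P-P_0)/t .
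\]
The Kudla--Millson form $BP_0$ is invariant under the maximal compact subgroup of $\U(V_v)$, and has the type of $\cL^{N+1}$ under that of $\U(W_v)$. The elements $\sum A_au_a$, $Bt$ and $t\sum u_a\eta_a$ are invariant under both groups. Hence $\Xi_0,\Xi_1,\Psi$ transform like $BP_0$.

\begin{lem}[Key Lemma 1]\label{key1}
Put $\nabla=\partial+\bar\partial+\delta$. Then
\[
\nabla\Xi_0=\nabla\Xi_1=0,\qquad\nabla\Psi=\Xi_1-\Xi_0 .
\]
As forms on the ball of $V_v$, we have $\Xi_0\in F^q$ and $\Xi_1\in\bar F^1$, and the component of degree $0$ of $\Psi$ is $t^k\eta_1\cdots\eta_q$.
\end{lem}
\begin{proof}
On polynomials in $A_a,B,u_a,t,\eta_a$ we have $\partial_{x_{ja}}=\xi_j\partial_{A_a}$ and $\partial_{y_j}=\bar\xi_j\partial_B$. With $\kappa=\sum\xi_j\bar\xi_j$, this gives
\[
\nabla=\sum_a(A_a+t\eta_a)u_a+Bt+\kappa\Bigl(\partial_t\partial_B-\sum_a\eta_a\partial_{A_a}\partial_B-\sum_a\partial_{A_a}\partial_{u_a}\Bigr).
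\]
Since $(A_a+t\eta_a)P=0$ and $\partial_tP=\sum\eta_a\partial_{A_a}P$, we get $\nabla\Xi_1=0$. The element $\Psi$ involves neither $B$ nor the $u_a$, and $A_aP_0=0$. Hence
\[
\nabla\Psi=-\sum u_a\eta_aP_0+B(P-P_0)=\Xi_1-\Xi_0 .
\]
As $\nabla^2=0$ on invariant elements, $\nabla\Xi_0=0$. The last assertions are read off from the definitions.
\end{proof}

\subsection{Key Lemma 2}
\begin{lem}[Key Lemma 2]\label{key2}
Let $V$ be an anisotropic hermitian plane, of signature $(1,1)$ at the places of a set $I\neq\emptyset$ and positive definite at the others. Let $\mathscr E_V(\varphi)$ be the average of $\theta_V(\varphi\ot\Psi^I)(h,\cdot)$ over $h\in[\U(V)]$.
\begin{enumerate}
\item[(i)] The class of $\theta_V(\varphi\ot\Psi^I)(h,\cdot)$ in $H^{q|I|}(\cL^2)_\C$ depends only on $\det h$.
\item[(ii)] $\mathscr E_V(\varphi)$ is a harmonic cusp form. Under \eqref{H}, it is non-zero for some $\varphi$ which depends only on $V\ot\A_f$.
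\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $\Psi^i$ be the part of $\Psi$ of degree $i$ in $\xi$. Since $q\ge2$, neither $\Xi_0$ nor $\Xi_1$ has a component of type $(1,0)$ on the ball of $V_v$. So Key Lemma 1 gives $\partial\Psi^0=-\delta\Psi^1$ at each $v\in I$. Thus the class is an anti-holomorphic function on the Shimura variety of $\U(V)$. This variety is compact, so the function is locally constant. Strong approximation for $\mathrm{SU}(V)$ now gives (i).

(ii) At $v\in I$ we have $Y_a^+t^k=x_{1a}y_1t^k=X_1^-(x_{1a}t^{k-1})$, which vanishes on averaging. So $\mathscr E_V(\varphi)$ is harmonic. It is cuspidal because lifts to $\U(1,1)$ from the definite group $\U(W_{0,v})$ are infinite-dimensional.

We apply the Rallis inner product formula (\cite{Li} for $n\ge5$, \cite{GQT,Ya} for $n=3$). The square norm of $\mathscr E_V(\varphi)$ is a non-zero multiple of
\[
L(\mu,n/2)\,L(\mu,k/2)\prod_wZ_w^* .
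\]
Here $Z_w^*$ is the normalized integral over $\U(V_w)$ of the matrix coefficient of $\varphi\ot\Psi^I$; this integral converges since $n\ge3$. We have $L(\mu,k/2)=L(\psi,k)\ne0$, by \eqref{H} if $k=1$ and by the Euler product if $k\ge3$.

At a real place outside $I$ the matrix coefficient is constant. At $v\in I$, the vector $t^k$ is a product of extreme weight vectors for $\mathrm{SU}(1,1)$, so its matrix coefficient is a positive multiple of a power of $\cosh$. Thus $Z_v^*\ne0$ at all real places.

At a finite place, $Z_w^*$ is not identically zero if the trivial character has a non-zero local lift to $\U(W_w)$ \cite[\S11]{GQT}. This holds at split places. At a non-split place, the first occurrences in the two Witt towers have dimensions adding up to $6$ \cite{SZ}, which settles the case $n\ge5$. For $n=3$ we must exclude an occurrence in dimension one. The $L$-parameter of a lift from $\U(1)$ is a sum of two unitary characters \cite{GI}, and that of a character of $\U(V_w)$ is not.
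\end{proof}

\subsection{Key Lemma 3}
For $m\ge1$ put $\bV_m=\bU\oplus\la1\ra^{m-1}$ and $V_m^v=U^{\{v\}}\oplus\la1\ra^{m-1}$. There is a tower $X_m$ of smooth projective varieties over $K$, with an action of $\U(\bV_m)$, whose base change by each $v\in\Phi$ is the Shimura variety of $\U(V_m^v)$ \cite[App.~C]{Liu}. There are morphisms $X_m\to X_{m'}$ for $m\le m'$ which are the natural ones at every $v$. This follows from the functoriality of the conjugation of Shimura varieties \cite[II.4]{Mi}, applied at the special point given by $X_1$.

For $m\ge3$ we use the following theorem of Liu \cite[\S4]{Liu}. Let $\omega_{m,i}$ be the finite Weil representation of $\bV_m\ot W_i$, and let $\chi$ be a character of $\U(1)(F)\backslash\U(1)(\A_f)$. Then the $\chi$-coinvariants $\omega_{m,i,\chi}$ under the centre are irreducible, and the corresponding isotypic part of the motive $H^1(X_m)$ is $\omega_{m,i,\chi}\ot M_i$, where $M_i=M(\mu_iN^{1/2})$. The other sign convention gives $\bar\mu_i$ for every $i$; it is converted to this one by conjugating $X_m$ over $F$. Note that $M_1\ot\dots\ot M_n=M$.

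\begin{lem}[Key Lemma 3]\label{key3}
There are bases $\gamma_v$ and, for $m\ge3$, $\U(\bV_m)$-equivariant maps
\[
\Theta_m\colon\omega(\bV_m)\to H^0(\cL^m)\ot\Hom(M,H^n(X_m))
\]
such that, for every $v\in\Phi$,
\[
\Theta_m(\varphi)(\gamma_v)=\pi^{-n/2}\,[\theta_{V_m^v}(\varphi\ot BP_0)].
\]
\end{lem}
\begin{proof}
We first treat a single line $W_i$ with $i\le q$. For $\varphi\in\omega_{m,i}$, the theta series $\alpha^v(\varphi)$ of $\varphi\ot A_i$ is a holomorphic $1$-form on $X_m\ot_v\C$. Put $\Phi^v=\Phi-v+\bar v$. By (P1), the coefficients of $\alpha^v(\varphi)$ on the Hecke orbit of the base point are algebraic multiples of
\[
p(\Phi^v,\Phi^v)^{1/2}\,\Omega^{m-1}\sqrt\pi\,p(v,\Phi)\sim\sqrt\pi\,\Omega^m\,p(\Phi,v)^{-1}p(v,v)^2 .
\]
By (P2), algebraic cotangent vectors at these points have coefficients in $\Qb\,\pi p(v,v)^2$. The orbit is Zariski dense, so $\alpha^v(\varphi)$ is $\pi^{-1/2}\Omega^mp(\Phi,v)^{-1}$ times an algebraic form. By Liu's theorem and (P3), its periods lie in $\Qb\sqrt\pi\,\Omega^m$. Hence, given a Betti basis $\gamma_{i,v}$ of $M_i$, there is an equivariant map
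\[
\beta_m^v\colon\omega_{m,i}\to\Hom(M_i,H^1(X_m)),\qquad
\beta_m^v(\varphi)(\gamma_{i,v})=[\alpha^v(\varphi)]/(\sqrt\pi\,\Omega^m).
\]

We claim that $\beta_m^v$ is independent of $v$ after rescaling the $\gamma_{i,v}$. Lifts of characters of $\U(1)$ to spaces of dimension at least $3$ are non-zero as soon as their archimedean components are \cite{Li}. So each central component $\beta^v_{m,\chi}$ is non-zero. Fix $v_0\in\Phi$. By multiplicity one, $\beta^v_{m,\chi}=c(m,\chi)\beta^{v_0}_{m,\chi}$ with $c(m,\chi)\in\Qb^\times$. For $h\ge3$ we have
\[
\beta^v_{m+h,\chi}(\varphi\ot\varphi')|_{X_m}=\sum_{\chi'}\beta^v_{m,\chi'}(\varphi)\,g_{\chi/\chi'}(\varphi').
\]
Here $g$ is $\Omega^{-h}$ times the theta functional of $\la1\ra^h\ot W_i$ on the vacuum. It does not depend on $v$, and all its central components are non-zero for the same reason as before. Hence $c(m+h,\chi)=c(m,\chi')$ for all $\chi,\chi'$. So $c$ is constant, which proves the claim. Complex conjugation gives the same statements for $W_n$ and the form $B$.

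Put $\gamma_v=\bigotimes_i\gamma_{i,v}$. Since $\nabla\Xi_1=0$, the form $\delta(BP_0)$ is $(\partial+\bar\partial)$-exact. So $[\theta_{V_m^v}(\varphi\ot BP_0)]$ is a holomorphic section of $\cL^m\ot H^n(X_m\ot_v\C,\C)$ on $Y$. For $g\in\U(W)(\A_f)$, write $\omega(g)\varphi=\sum\varphi_1\ot\dots\ot\varphi_n$. The value of the section at $g$ is
\[
\pm\pi^{n/2}\,\Omega^{mn}\sum\bigl(\beta_m(\varphi_1)\cup\dots\cup\beta_m(\varphi_n)\bigr)(\gamma_v).
\]
The cup products are morphisms $M\to H^n(X_m)$ independent of $v$. The lemma follows from \eqref{alg} and the density of the points $[y_0,g]$.
\end{proof}

\section{Proof of the Period Formula}

\subsection{Products of theta series}
Choose a totally positive $b\in F$ such that $-ba^d$ is not a local norm from $K$ at some finite place. Put $\bU_j=\la ba^j\ra$ for $0\le j\le d$. For $|J|=j$, let $\tilde U^J$, $\tilde\vartheta^J$ and $\tilde\theta^J$ be the line, the functional and the theta series attached to $(\bU_j,J)$. Let $U^v$ and $\vartheta^v$ be those attached to $(\bU,\{v\})$.

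For each $j<d$, fix an isometry $\bU_j\oplus\bU\cong\bU_{j+1}\oplus\la1\ra$, and a corresponding isomorphism of the finite Weil representations over $\Qb$. For $|I|=j+1$ put $V^I=\tilde U^I\oplus\la1\ra$ and $\mathscr E^I=\mathscr E_{V^I}$. The plane $V^I$ is anisotropic: at a real place if $I\ne\Phi$, and by the choice of $b$ if $I=\Phi$. By Key Lemma 2 (i), averaging over $[\U(\tilde U^I)]$ gives the same class as averaging over $[\U(V^I)]$. So, in cohomology,
\begin{equation}\label{prod1}
\tilde\theta^I(\varphi)\cdot\theta_{\la1\ra}(\varphi'\ot1)=\mathscr E^I(\varphi\ot\varphi').
\end{equation}

Let $I=J\sqcup\{v\}$. Let $\iota$ be the isomorphism between the ad\`elic Weil representations of $\tilde U^J\oplus U^v$ and $V^I$ which is the fixed one at the finite places and matches lines of equal sign at the real places. The two planes are isometric over $K$. So for a suitable $h\in\U(V^I)(\A)$, the operator $\omega(h)\iota$ covers a rational isometry. By the uniqueness of the theta functional,
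\begin{equation}\label{functional}
\tilde\vartheta^J\ot\vartheta^v=c'(J,v)\,\vartheta_{V^I}\circ\omega(h)\circ\iota .
\end{equation}
We have $c'(J,v)\in\Qb^\times$, because $h_\infty$ has algebraic entries and both functionals are normalized by rational Schr\"odinger models. Define $c(J,v)$ by $c'(J,v)\Psi^J\wedge\Psi^{\{v\}}=c(J,v)\Psi^I$. Key Lemma 2 (i) gives, in cohomology,
\begin{equation}\label{prod2}
\tilde\theta^J(\varphi)\wedge\theta^v(\varphi')=c(J,v)\,\mathscr E^I(\varphi\ot\varphi').
\end{equation}
If $v\in J$, the left side is zero for reasons of degree, and we put $c(J,v)=0$. Define a product $E_j\times E_1\to E_{j+1}$ by $e_J\cdot e_v=c(J,v)e_{J\cup\{v\}}$.

\begin{lem}\label{mult}
Under \eqref{H}, we have $\Lambda_j(\bU_j)\cdot\Lambda_1(\bU)\subset\Lambda_{j+1}(\bU_{j+1})$.
\end{lem}
\begin{proof}
Take $\varphi$ as in Key Lemma 2 (ii). The forms $\mathscr E^I(\varphi)$, $|I|=j+1$, are non-zero harmonic cusp forms of different types. So $e_I\mapsto\mathscr E^I(\varphi)$ defines an injection $E_{j+1}\to H^{q(j+1)}(\cL^2)_\C$. By \eqref{prod1}, it maps $\Lambda_{j+1}(\bU_{j+1})$ to algebraic classes. By Lemma \ref{structure}, no other element is mapped to an algebraic class. By \eqref{prod2}, the image of an element of $\Lambda_j(\bU_j)\cdot\Lambda_1(\bU)$ is a sum of cup products of algebraic classes, and so is algebraic.
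\end{proof}

\begin{lem}\label{sign}
We have $(e_J\cdot e_v)\cdot e_w=-(e_J\cdot e_w)\cdot e_v$.
\end{lem}
\begin{proof}
We may assume that $v$ and $w$ are distinct and not in $J$. On a sum of two equal lines, let $s$ be the isometry exchanging them, and let $f$ be the operator exchanging the two factors of the Weil representation. Then $f$ is a scalar multiple of $\omega(s)$. The action on the vacuum shows that the scalar is $1$ for positive real lines and $(-1)^k$ for negative ones. Both global operators fix $\vartheta^v\ot\vartheta^v$. Hence $f=(-1)^k\omega(s)$ on $\omega(\bU)\ot\omega(\bU)$.

Put $V=\tilde U^{J\cup\{v,w\}}\oplus\la1\ra^2$. Applying \eqref{functional} twice compares each of
\[
\tilde\vartheta^J\ot\vartheta^v\ot\vartheta^w,\qquad\tilde\vartheta^J\ot\vartheta^w\ot\vartheta^v
\]
with $\vartheta_V$, through the same isomorphism at the finite places. The two functionals differ by the exchange of the last two factors. At the finite places this exchange is $f$. At the real places, the two resulting matchings with $V$ differ by a permutation of positive lines. Therefore
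\[
c'(J,v)\,c'(J\cup\{v\},w)\,\vartheta_V\circ\omega(h)=(-1)^kc'(J,w)\,c'(J\cup\{w\},v)\,\vartheta_V
\]
for some $h\in\U(V)(\A)$. The line spanned by $\vartheta_V$ determines the rational points of the Heisenberg group. So $h$ is rational, and it fixes $\vartheta_V$. Exchanging $\Psi^{\{v\}}$ and $\Psi^{\{w\}}$ gives the further sign $(-1)^q$, and $k+q$ is odd.
\end{proof}

\subsection{The class of top degree}
\begin{lem}\label{top}
The line $\Lambda_d(\bU_d)$ is spanned by $\pi^{dn/2}L(\mu,n/2)^{-1}e_\Phi$.
\end{lem}
\begin{proof}
Take $\varphi$ with $\theta=\tilde\theta^\Phi(\varphi)\ne0$. Its complex conjugate $\bar\theta$ is a holomorphic cuspidal section of $\Omega_Y^{dq}\ot\cL^{-1}$. By (P1), its values on $\U(W)(\A_f)$ lie in $\Qb\,\pi^{dk/2}\Omega^{n+2k}$. By (P2) and \eqref{alg}, the algebraic sections of this bundle are those with values in $\Qb\,(\pi^d\Omega^4)^q\Omega^{-n}$. Since $4q-n=n+2k$, the section $\pi^{dn/2}\bar\theta$ is algebraic.

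By Gauss--Bonnet, the volume of $Y$ in our frame is $\sim\pi^{dq}$. So Lemma \ref{norm} shows that the Serre pairing of $\theta$ with this section is
\[
(2\pi i)^{-dq}\,\pi^{dn/2}\int_Y\theta\wedge\bar\theta\sim\pi^{-dn/2}L(\mu,n/2).
\]
A non-zero multiple of $\theta$ is algebraic by Lemma \ref{structure}, and the pairing determines this multiple.
\end{proof}

We can now prove Theorem \ref{period}. By Lemma \ref{mult}, the product $(\cdots(e_\emptyset\cdot\lambda_1)\cdots)\cdot\lambda_d$ lies in $\Lambda_d(\bU_d)$. By Lemma \ref{sign}, it equals $c\det(\lambda_{iv})\,e_\Phi$ with $c\in\Qb^\times$. The theorem follows from Lemma \ref{top}.\qed

\section{Proof of the Regulator Formula}

We construct the extensions from $\Theta_m$, for large $m$, by restricting to the finite scheme $X_1$ and dividing by theta series. To make this canonical, we first remove the cohomology of $X_m$ in degrees below $n$.

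\subsection{Step 1: Vanishing in low degrees}
Put $V'=\la1\ra^{2n}$, and fix a prime $\mathfrak l$ of $F$ which splits in $K$. In $\U(V')(F_{\mathfrak l})=\mathrm{GL}_{2n}(F_{\mathfrak l})$, let $Z$ be the group of matrices $\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ with $z\in M_n(\mathscr O_{\mathfrak l})$. Let $\rho$ be the character of $Z$ obtained by applying a non-trivial additive character of the residue field to $\operatorname{tr}z$.

Up to characters of the determinants, the Weil representation of $\mathrm{GL}_m\times\mathrm{GL}_r$ is the Schwartz space of $m\times r$ matrices. After a partial Fourier transform, $Z$ acts on it through characters given by $n\times n$ matrices of rank at most $r$, and all such matrices occur. Every matrix that gives $\rho^{\pm1}$ is invertible. Thus
\begin{equation}\label{rank}
\rho^{\pm1}\text{ occurs in this representation if and only if }r\ge n .
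\end{equation}

\begin{lem}\label{nozero}
There are $\rho$-eigenvectors $\varphi_1,\dots,\varphi_s\in\omega(V')$ such that the algebraic sections $G_i=\theta_{V'}(\varphi_i\ot1)(1,\cdot)$ of $\cL^{2n}$ have no common zero on $Y$.
\end{lem}
\begin{proof}
By \eqref{rank} there is a $\rho$-eigenvector $\varphi\neq0$. The classical theta function attached to $\varphi\ot1$ on $(V'\ot W)_\infty$ is not zero. So it is non-zero at a rational point which is arbitrarily small at $\mathfrak l$. Translating $\varphi$ by this point away from $\mathfrak l$, we get an eigenvector whose theta series is non-zero. The space of eigenvectors is stable under $\U(W)(\A_f)$, and Hecke orbits are dense. Hence their theta series have no common zero. Finitely many suffice since $Y$ is noetherian.
\end{proof}

For $S\subset\{1,\dots,s\}$, let $X_S$ be the variety $X_{1+2n|S|}$ attached to $\bU\oplus V'^{\,S}$. We take small compatible levels normalized by $Z^S$. A superscript $\rho$ denotes the summand on which each factor of $Z^S$ acts by $\rho$.

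\begin{lem}\label{vanish}
If $S\ne\emptyset$, then $H^i(X_S)^\rho=0$ for $i<n$.
\end{lem}
\begin{proof}
Let $m=1+2n|S|$. By \cite[Theorem 7.2]{BMM}, if $3(\alpha+\beta)+|\alpha-\beta|<2m$, the primitive cohomology of type $(\alpha,\beta)$ is spanned by theta lifts from unitary groups in $\alpha+\beta$ variables, up to twists by characters. The inequality holds for $\alpha+\beta<n$. The lemma follows from \eqref{rank} and the Lefschetz decomposition.
\end{proof}

\subsection{Step 2: Construction of the extensions}
The cohomology of a variety $X$ over $K$ lifts to a functor $R\Gamma(X)$ with values in the derived $\infty$-category of Nori motives, compatibly with the Hodge realization \cite{HM,Tu}. For $S\subset T\subset\{1,\dots,s\}$ put
\[
C(S,T)=R\Gamma(Y,\cL^{1+2n|T|})\ot_{\Qb}R\Hom(M,R\Gamma(X_S)^\rho),
\]
where the first factor is the Zariski cohomology of the open variety $Y$. For $S'\subset S$ and $T\subset T'$ there is a map $C(S,T)\to C(S',T')$, given by restriction and multiplication by $G_{T'\setminus T}=\prod_{i\in T'\setminus T}G_i$. Let $\mathscr P$ be the poset of pairs $(S,T)$ with $S\ne\emptyset$.

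By Lemma \ref{vanish}, these complexes have no cohomology in degrees below $n$ when $(S,T)\in\mathscr P$. Hence
\begin{equation}\label{lim}
H^n\bigl(\holim_{\mathscr P}C(S,T)\bigr)=\lim_{\mathscr P}H^0(\cL^{1+2n|T|})\ot\Hom(M,H^n(X_S)^\rho).
\end{equation}
Fix $\varphi\in\omega(\bU)$ with non-zero image in $\sigma(\bU)$, and put $\varphi_S=\varphi\ot\bigotimes_{i\in S}\varphi_i$. For $S'\subset S$ we have
\begin{equation}\label{restrict}
\theta(\varphi_S\ot\Xi)|_{X_{S'}}=G_{S\setminus S'}\,\theta(\varphi_{S'}\ot\Xi)\qquad(\Xi=BP_0,\ \Xi_0,\ \Xi_1,\ \Psi),
\end{equation}
because the $\xi_j$ and $\bar\xi_j$ normal to $X_{S'}$ restrict to zero. By Key Lemma 3, the elements $G_{T\setminus S}\,\Theta_{1+2n|S|}(\varphi_S)$ are therefore compatible. They define an element $\Theta$ of \eqref{lim}.

Restriction to $X_\emptyset=X_1$ gives the first of the maps
\begin{equation}\label{descent}
\holim_{\mathscr P}C(S,T)\longrightarrow\holim_{\mathscr P}C(\emptyset,T)\longleftarrow C(\emptyset,\emptyset).
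\end{equation}
The second is a quasi-isomorphism. Indeed, for fixed $T_0\ne\emptyset$, the pairs with $T\subset T_0$ form the poset of intervals of the contractible poset of non-empty subsets of $T_0$. So the middle limit may be taken over the non-empty sets $T$ alone. It is then computed by the Koszul complex of $G_1,\dots,G_s$ with its first term removed, which resolves $\cL$ by Lemma \ref{nozero}.

Thus $\Theta$ gives a class in $H^n(C(\emptyset,\emptyset))$. The scheme $X_1$ is finite over $K$, so the normalized trace is a morphism $R\Gamma(X_1)\to\one$. Applying it and taking a K\"unneth component, we obtain
\[
\mathscr U\in H^q(Y,\cL)\ot\Ext^1(M,\one).
\]

\subsection{Step 3: Computation of the regulators}
Fix $v\in\Phi$. Let $\mathscr A(S,T)$ be the $\rho$-part of the complex of smooth $\cL^{1+2n|T|}$-valued forms on $Y(\C)\times(X_S\ot_v\C)(\C)$ which have type $(0,*)$ along $Y$. Its differential is $\nabla$, and it carries the filtrations $F$ and $\bar F$ coming from $X_S$. Put
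\[
D(S,T)=\mathrm{Cone}\bigl(F^q\mathscr A\oplus\bar F^1\mathscr A\to\mathscr A\bigr)[-1].
\]
The Hodge realization, followed by evaluation at $\gamma_v$, is a map of diagrams $C\to D$. For $S=\emptyset$ we have $D=\mathscr A[-1]$, and the induced map on $\Ext^1(M,\one)$ is $\pm r_v/2\pi i$.

Let $S\ne\emptyset$. Hodge theory on the compact manifold $X_S$ and Lemma \ref{vanish} show that $D(S,T)$ has no cohomology in degrees below $n$, and that
\[
H^n(D(S,T))=H^0(\cL^{1+2n|T|})\ot H^{q,1}(X_S\ot_v\C)^\rho .
\]
So an element of $H^n(\holim_{\mathscr P}D)$ is determined by its images in these groups.

By Key Lemma 1, the triples
\[
\pi^{-n/2}\,G_{T\setminus S}\,\bigl(\theta(\varphi_S\ot\Xi_0),\ \theta(\varphi_S\ot\Xi_1),\ \theta(\varphi_S\ot\Psi)\bigr)
\]
are $n$-cocycles in $D(S,T)$. By \eqref{restrict} they are strictly compatible, so they define an element of $H^n(\holim_{\mathscr P}D)$. The part of $(\Xi_0,\Xi_1,\Psi)$ of degree zero along $Y$ is $(BP_0,BP_0,0)$. By Key Lemma 3, this element is the image of $\Theta$.

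The same formula gives compatible cocycles for $S=\emptyset$. So under \eqref{descent}, the image of $\Theta$ corresponds to the cocycle
\[
\pi^{-n/2}\bigl(0,0,\theta(\varphi\ot t^k\eta_1\cdots\eta_q)\bigr)\in D(\emptyset,\emptyset).
\]
Averaging over $X_1$, we find
\begin{equation}\label{final}
r_v(\mathscr U)=\pm2i\,\pi^{-k/2}\,\theta^v(\varphi)\quad\text{in }H^q(Y^{an},\cL).
\end{equation}

The boundary of the minimal compactification of $Y$ has codimension $dq$, and $q\le dq-2$. By the higher Koecher principle \cite{La} and the comparison theorem \cite[VI.2.1]{Har}, the maps
\[
H^q(\cL)_\C\to H^q(Y,\cL)_\C\to H^q(Y^{an},\cL)
\]
are isomorphisms at each level. So \eqref{final} holds in $H^q(\cL)_\C$.

Finally, $e_v\mapsto\theta^v(\varphi)$ embeds $\Lambda_1(\bU)$ in $H^q(\cL)$. Apply a $\Qb$-linear retraction of this embedding to $\mathscr U$, and write the result as $\sum_i\lambda_i\ot u_i$. Then \eqref{final} becomes
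\[
\sum_ir_v(u_i)\,\lambda_i=\pm2i\,\pi^{-k/2}e_v\qquad(v\in\Phi).
\]
Dividing $\gamma_v$ by $\pm2i$ gives Theorem \ref{reg}.\qed

\end{document}
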